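# Sharp Time Hierarchies for Branching Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge2$ and $\varepsilon>0$, we give an explicit function of $n$ bits that a branching program of width $6$ computes by reading its input $k$ times, but for which every deterministic branching program with at most $(k-\varepsilon)n$ queries per input has size $2^{\Omega(n)}$. In particular, the semantic read-$k$ hierarchy is strict, with an exponential gap at every level.

For syntactic read-$(k-1)$ programs, even nondeterministic or randomized ones, the construction gives a lower bound of $\exp(n/2^{O(\sqrt k)})$. This separates consecutive levels for $k$ up to $\Theta(\log^2 n)$. Thathachar's separation applies for $k=O(\sqrt{\log n})$, and the lower bound of Borodin, Razborov and Smolensky applies for $k=O(\log n)$. We also obtain sharp hierarchies for monotone read-$k$ circuits and for the approximation factor of $(\min,+)$ circuits.

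## 1 Introduction

A branching program over an alphabet $\Sigma$ is a directed acyclic graph with a source, an accepting sink and a rejecting sink. Each non-sink node queries a variable and has one outgoing edge for each letter. Nondeterministic and randomized programs may also have nodes with two unlabelled outgoing edges, at which they guess or toss a fair coin. The *size* of a program is its number of nodes. Time corresponds to the number of queries, and space to the logarithm of the size.

A layered program is *oblivious* if all nodes of a layer query the same variable. Its *width* is the size of its largest layer. Unless stated otherwise, programs are deterministic and $|\Sigma|=2$.

**Definition 1.1 (Length and read-$k$ programs).** The *length* of a deterministic program is the largest number of queries it makes on an input. The program is *semantically read-$k$* if on every input it queries each variable at most $k$ times. A program of any kind is *syntactically read-$k$* if each variable is queried at most $k$ times on every path, including paths that no input follows.

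We study how much memory one additional reading of the input can save.

**Syntactic read-$k$ programs.** Exponential lower bounds for this model were proved by Okol'nishnikova [Oko91] and by Borodin, Razborov and Smolensky.

**Theorem 1.2 ([BRS93]).** *Some explicit Boolean function requires nondeterministic syntactic read-$k$ programs of size $\exp(\Omega(n/(4^kk^3)))$.*

Thathachar then separated consecutive values of $k$.

**Theorem 1.3 ([Tha98]).** *For every $k\ge 2$, some explicit Boolean function has a syntactic read-$k$ program of linear size, but requires nondeterministic syntactic read-$(k-1)$ programs of size $\exp(\Omega(n^{1/k}4^{-k}k^{-4}))$.*

Theorem 1.2 becomes trivial at $k=\Theta(\log n)$, and Theorem 1.3 at $k=\Theta(\sqrt{\log n})$. Multiparty communication gives length lower bounds of order $n\log^2 n$ in two other settings: oblivious programs [BNS92], and programs over very large alphabets [BV02].

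**Programs of linear length.** A bound on running time constrains only the paths that inputs follow, and this makes lower bounds much harder. Beame, Jayram and Saks [BJS01] handled Boolean programs of length slightly above $n$. Ajtai reached every linear length, and Beame, Saks, Sun and Vee improved the dependence on $k$.

**Theorem 1.4 ([Ajt05, BSSV03]).** *Some explicit Boolean function requires size $2^{\Omega(n)}$ for programs of length $kn$, for every constant $k$. The bound remains $2^{n^{\Omega(1)}}$ for $k$ up to $\Theta(\sqrt{\log n/\log\log n})$.*

These bounds come with no small program of nearly the same length, so they do not separate one level from the next. To our knowledge, no separation of semantic read-$k$ from semantic read-$(k-1)$ programs was known for any $k\ge3$.

### 1.1 Results

Throughout, $c$ is a sufficiently large absolute constant. *Explicit* means computable in time polynomial in $n$, uniformly in the parameters.

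**Theorem 1.5.** *Let $k\ge2$, $0<\varepsilon\le1$ and $n\ge(k/\varepsilon)^{ck^2}$. There is an explicit function $f$ of $n$ bits that has an oblivious read-$k$ program of width $6$, such that every branching program of length at most $(k-\varepsilon)n$ for $f$ has size at least*
$$\exp\big(n/(k/\varepsilon)^{ck^2}\big).$$

For fixed $k$ and $\varepsilon$, removing $\varepsilon n$ queries thus raises the size from $O(n)$ to $2^{\Omega(n)}$. Taking $\varepsilon=1$ gives a hierarchy over a range of the same order as in Theorem 1.4.

**Corollary 1.6.** *There is a constant $c'>0$ such that, for $2\le k\le c'\sqrt{\log n/\log\log n}$, some function with a read-$k$ program of size $O(kn)$ requires semantic read-$(k-1)$ programs of size $2^{n^{0.9}}$.*

In the syntactic model, we improve on both Theorem 1.2 (for large $k$) and Theorem 1.3.

**Theorem 1.7.** *Let $k\ge2$ and $n\ge2^{c\sqrt k}$. There is an explicit function $f$ of $n$ bits that has an oblivious read-$k$ program of width $6$, such that every nondeterministic syntactic read-$(k-1)$ program for $f$ or for $\neg f$ has size at least*
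$$\exp\big(n/2^{c\sqrt k}\big).$$
*The same bound holds for randomized syntactic read-$(k-1)$ programs with error at most $\frac12-\exp(-n/2^{c\sqrt k})$.*

This bound is $2^{n^{\Omega(1)}}$ for $k$ up to a constant times $\log^2 n$.

Our last theorem covers three further models. Following Jukna [Juk23], a monotone circuit is *read-$k$* if every prime implicant of its function is the set of variables of some monomial that the circuit formally produces with individual degrees at most $k$. Other monomials are unrestricted. Jukna separated read-$2$ from read-$1$ circuits.

A $(\min,+)$ circuit *approximates* a set family within factor $\alpha$ if, for all nonnegative weights, its output lies between $\mathrm{OPT}$ and $\alpha\cdot\mathrm{OPT}$. Here $\mathrm{OPT}$ is the least weight of a set in the family. Jukna and Seiwert [JS20] studied this model of dynamic programming and proved a hierarchy of factors for maximization.

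**Theorem 1.8.** *Fix $k\ge2$ and $0<\varepsilon\le1$. For infinitely many $n$, there are explicit examples of each of the following, on $\Theta(n)$ variables.*

1. *A function over an alphabet of constant size that has an oblivious read-$k$ program of constant width, and for which a nondeterministic program needs size $2^{\Omega(n)}$ if every accepted input has an accepting computation with at most $(k-\varepsilon)n$ queries. This function has exactly $n$ variables.*
2. *A monotone function that has read-$k$ circuits of size $O(n)$ and requires read-$(k-1)$ circuits of size $2^{\Omega(n)}$.*
3. *A set family that $(\min,+)$ circuits of size $O(n)$ approximate within factor $k$, while factor $k-\varepsilon$ requires size $2^{\Omega(n)}$.*

### 1.2 Proof Overview

We partition the variables into blocks in $k$ ways. The hard function tests whether the sum, over all blocks, of the product of the variables in the block vanishes in a finite field. Thathachar [Tha98] used such a function with the hyperplanes of a grid as blocks. Our blocks come from an expander.

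**Decomposing the computation.** We first write a syntactic read-$(k-1)$ computation as a short sum of products. Each factor depends on few variables, and each variable appears in at most $k-1$ factors. For branching programs, such decompositions go back to [Oko91, BRS93]. For circuits, we use the vector of individual degrees and the frontier edges of Kumar, Oliveira and Saptharishi [KOS19], who refine the depth reduction of [VSBR83].

**The cost of a missing read.** By expansion, a small set of variables rarely contains a substantial part of two blocks through the same variable. A typical variable lies in $k$ blocks but in at most $k-1$ factors, so one of its blocks is barely met by any of those factors. We distribute the factors among about $\sqrt k$ players and find many blocks in which each player misses a variable. The discrepancy method of [BNS92] then applies.

**General programs.** Here the variables read in a time segment depend on the input. From [Ajt05, BSSV03] we borrow the random grouping of segments, the notions of core and stem, and the choice of a scale at which one read count dominates. We need more than a dense rectangle, because its two sides must be matched through the blocks. To obtain this, we associate with each input a distribution on pairs of variables in a common block, and show that it changes little within a stem. An entropy calculation then gives a dense rectangle on the sampled pairs.

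## 2 Preliminaries

The variables are indexed by a set $V$ of size $n$. Logarithms are to base $2$, and $\|\cdot\|$ is the $\ell_1$ norm. Expectations over inputs are uniform unless stated otherwise.

### 2.1 Circuits and parse trees

A *circuit* over $\Sigma$ has $\wedge$ and $\vee$ gates of fan-in two. Its leaves are constants or literals $[x_v=a]$, and its size is its number of nodes.

A *parse tree* at a gate is obtained by unfolding the circuit below that gate, keeping both children of each $\wedge$ and one child of each $\vee$. A circuit accepts $x$ exactly when some parse tree at its output has all its leaves true on $x$. We call such a tree *accepting*.

A circuit is *syntactically read-$h$ on $W\subseteq V$* if every parse tree has at most $h$ leaves on $x_v$, for each $v\in W$. A nondeterministic program of size $s$ gives a circuit of size $O(|\Sigma|s)$ whose parse trees correspond to its paths.

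### 2.2 Block systems and the hard function

**Definition 2.1 (Block system).** Let $k\ge2$ and $0<\tau\le1/k$. A *$(k,\tau)$-system* consists of $k$ partitions of $V$ into *blocks* of a common size $b$, such that:

- $1/\tau\le b\le\tau^{-40}$ and $b\le\tau^2n$;
- if $X$ and $Y$ are unions of blocks from two different partitions, and $|X|,|Y|\le z\le\tau^2n$, then $|X\cap Y|\le2\tau^2z$.

In particular, two distinct blocks share at most $2\tau^2b\le\tau b$ elements.

**Lemma 2.2.** *For all such $k$ and $\tau$, there is a $b$ for which explicit $(k,\tau)$-systems exist on $n=b\ell^2$ elements, for every integer $\ell\ge1/\tau$.*

*Proof.* The Margulis–Gabber–Galil graph consists of eight explicit permutations of $\mathbb Z_\ell^2$. The average of their matrices has operator norm at most $5\sqrt2/8$ on vectors of mean zero [HLW06, Theorem 8.2].

Let $h$ be least with $(25/32)^h\le\tau^2$, and put $q=8^h$ and $b=q^2$. Then $q\ge\tau^{-2}\ge k$. Since $(32/25)^{17}>64$, we also have $b\le64\tau^{-34}\le\tau^{-40}$.

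Index the $q$ compositions of $h$ of the eight permutations as $\pi_y$, for $y\in\mathbb F_q$. Let $P$ be the average of their matrices. Choose distinct $a_1,\dots,a_k\in\mathbb F_q$, and put $V=\mathbb Z_\ell^2\times\mathbb F_q^2$. The $i$th partition consists of the fibres of
$$\varphi_i(u,y,y')=\pi_{y+a_iy'}(u).$$
Each fibre has size $b$.

For $i\ne j$, the indices $y+a_iy'$ and $y+a_jy'$ of a random element are independent and uniform. So for $X=\varphi_i^{-1}(H)$ and $Y=\varphi_j^{-1}(H')$,
$$|X\cap Y|=n\,\mathbb E_u\big[(P1_H)(u)\,(P1_{H'})(u)\big]\le\frac{|X||Y|}{n}+\Big(\frac{25}{32}\Big)^h\sqrt{|X||Y|}\le2\tau^2z.\qquad\square$$

**Definition 2.3 (The hard function).** Fix a block system and an odd prime $R$. Let $\Sigma=\mathbb F_R\setminus\{0\}$ and $Q=|\Sigma|$. For $x\in\Sigma^V$, put
$$\Phi(x)=\sum_{\text{blocks }B}\ \prod_{v\in B}x_v,\qquad f(x)=[\Phi(x)=0],\qquad\psi(x)=f(x)-1/R.$$

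A program can go through the blocks in turn, storing the current sum and the current product. So $f$ has an oblivious read-$k$ program of width $RQ$. For $R=3$, the inputs are bits and the width is $6$.

## 3 Loose variables and packings

This section contains the two properties of $f$ on which all our lower bounds rest.

**Definition 3.1 (Loose variables).** Given sets $S_1,\dots,S_r\subseteq V$, an element $v$ of a block $B$ is *loose in $B$* if $|S_j\cap B|\le\tau b$ for every $j$ with $v\in S_j$.

**Lemma 3.2.** *Suppose that $|S_j|\le\tau^3n$ for all $j$, and that $\sum_j|S_j|\le kn$. Among the elements that lie in fewer than $k$ of the sets, all but at most $k^3\tau n$ are loose in some block.*

*Proof.* Call $B$ *heavy for $j$* if $|S_j\cap B|>\tau b$. In each partition, the blocks that are heavy for $j$ cover at most $|S_j|/\tau\le\tau^2n$ elements. Hence the number of elements that lie in two blocks heavy for $j$ is at most
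$$\binom k2\cdot2\tau^2\cdot\frac{|S_j|}{\tau}\le k^2\tau|S_j|.$$
Discard these elements for every $j$. This removes at most $k^3\tau n$ elements.

Let $v$ be a remaining element that lies in fewer than $k$ sets. Each of these sets makes at most one of the $k$ blocks through $v$ heavy, so $v$ is loose in some block. $\square$

**Definition 3.3 (Packing).** Let $p\ge2$. A *$p$-packing of size $m$* consists of distinct elements $v_{l,i}$, for $l\in[m]$ and $i\in[p]$, such that:

- for each $l$, exactly one block contains all of $v_{l,1},\dots,v_{l,p}$;
- no block contains elements $v_{l,i}$ and $v_{l',i'}$ with $l\neq l'$.

Its *sides* are the sets $A_i=\{v_{l,i}:l\in[m]\}$.

**Lemma 3.4.** *Take a $p$-packing of size $m$ and fix all other variables arbitrarily. Let $G_1,\dots,G_p$ be $[0,1]$-valued functions of the remaining variables, where $G_i$ does not depend on $A_i$. Then*
$$\big|\mathbb E[\psi\, G_1\cdots G_p]\big|\le Q^{-m/8^p}.$$

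*Proof.* We have $\psi=\frac1R\sum_{\chi\ne1}\chi(\Phi)$, where $\chi$ ranges over the additive characters of $\mathbb F_R$. So it suffices to prove the bound with one nontrivial $\chi(\Phi)$ in place of $\psi$.

Write $y_{l,i}$ for the value of $v_{l,i}$. After the fixing, $\Phi$ is a sum over $l$ of multilinear polynomials in $y_{l,1},\dots,y_{l,p}$. The coefficient $c_l$ of $\prod_iy_{l,i}$ is a product of letters, so it is nonzero.

Apply the Cauchy–Schwarz inequality once for each side, as in [BNS92] (see also [VW08]). This removes the $G_i$ and replaces $\Phi$ by its $p$-fold difference, in which only the top monomials survive. With $y'$ an independent copy of $y$, we get
$$\big|\mathbb E[\chi(\Phi)G_1\cdots G_p]\big|^{2^p}\le\prod_{l=1}^m\mathbb E\,\chi\Big(c_l\prod_{i=1}^p(y_{l,i}-y'_{l,i})\Big).$$

In one factor, condition on the first $p-1$ differences. If one of them vanishes, the expectation is $1$. Otherwise it is $|\mathbb E_{y\in\Sigma}\chi(ay)|^2=Q^{-2}$, for some $a\ne0$. So each factor equals
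$$\theta=1-(1-1/Q)^{p-1}(1-Q^{-2}).$$

If $Q\ge p^2$, then $\theta\le p/Q\le Q^{-1/2}$. If $Q<p^2$, then $\ln Q\le2^p$ and $\theta\le1-2^{-p}\le Q^{-4^{-p}}$. In both cases $\theta^{m/2^p}\le Q^{-m/8^p}$. $\square$

## 4 Correlation with thin products

We now identify a class of functions with which $f$ has exponentially small correlation.

**Definition 4.1 (Thin product).** A *thin product over $W\subseteq V$* is a function $\prod_jT_j$, with $T_j:\Sigma^V\to[0,1]$, for which there are sets $S_j\subseteq W$ such that:

- $T_j$ depends only on the variables in $S_j\cup(V\setminus W)$;
- $|S_j|\le\tau^3n$ for all $j$;
- every element lies in at most $k-1$ of the sets $S_j$.

In this section and the next, we let $0<\beta\le1$ and set
$$p=\lceil\sqrt k\,\rceil,\qquad\tau=\frac{\beta}{32k^34^p},\qquad\eta=Q^{-\tau^{82}n}.\tag{4.2}$$

**Theorem 4.3.** *If $|W|\ge\beta n$ and $T$ is a thin product over $W$, then $|\mathbb E[\psi T]|\le\eta$.*

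*Proof.* By Lemma 3.2, at least $\beta n/2$ elements of $W$ are loose in some block. Call a block *rich* if at least $\beta b/(4k)$ elements of $W$ are loose in it. There are $kn/b$ blocks, so those that are not rich account for at most $\beta n/4$ of these elements. Hence there are at least $\beta n/(4b)$ rich blocks.

Say that two elements of a rich block $B$ *clash* if they lie together in some $S_j$ or in some other block. A loose element clashes with at most $2k\tau b$ elements of $B$, counting itself. We can therefore greedily select at least
$$\frac{\beta}{8k^2\tau}=4k\cdot4^p\ge p^24^p$$
elements of $B\cap W$, no two of which clash. From them, form $p$ disjoint lists of $p4^p$ elements each.

Give each factor $T_j$ to one of $p$ players, uniformly and independently. Player $i$ *misses* $v$ if she receives no $T_j$ with $v\in S_j$. This has probability at least $(1-1/p)^k\ge4^{-k/p}\ge4^{-p}$. These events are independent for the selected elements of $B$.

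So, except with probability $pe^{-p}\le1/2$, every player $i$ misses some element of the $i$th list. Fix an assignment for which this happens in at least $\beta n/(8b)$ rich blocks. In each of those blocks, mark one such element for each player.

Two of these blocks *conflict* if some block contains a marked element of each. Each conflicts with at most $pk^2b$ blocks, counting itself. A greedy choice thus gives a $p$-packing of size
$$m\ge\frac{\beta n}{8pk^2b^2},$$
in which player $i$ misses the whole side $A_i$.

Let $G_i$ be the product of the factors given to player $i$. Apply Lemma 3.4 and average over the fixed variables. The theorem follows, since $m/8^p\ge\tau^2n/b^2\ge\tau^{82}n$. $\square$

The constant $1$ is a thin product, and $|\psi|\ge1/R$ everywhere. This gives the following.

**Corollary 4.4.** *We have $|\mathbb Ef-1/R|\le\eta$. Moreover, if $T$ is as in Theorem 4.3 and $f$ is constant on the support of $T$, then $\mathbb ET\le R\eta$.*

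## 5 Decomposition into thin products

The next lemma is a Boolean form of the depth reduction in [KOS19]. We give a direct proof.

**Lemma 5.1.** *A circuit of size $s$ that is syntactically read-$(k-1)$ on $W$ computes a disjunction of at most $(8s)^{\tau^{-4}}$ Boolean-valued thin products over $W$.*

*Proof.* For a gate $g$, let $\mathrm{Var}(g)\in\mathbb N^W$ record, for each $v$, the largest number of leaves on $x_v$ in a parse tree at $g$. This vector is additive at $\wedge$ gates, and is the coordinatewise maximum at $\vee$ gates.

Fix a parse tree at the output. The *charge* of a node is its $\mathrm{Var}$ vector minus those of its children in the tree. Its *weight* is the norm of its charge. Charges are nonnegative and sum to $\mathrm{Var}(\text{output})$, so the total weight is at most $kn$. An $\wedge$ node has weight $0$, and a leaf has weight at most $1$.

Put $L=\tau^3n/2\ge1$, and cut the tree into connected pieces in two steps.

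1. Make each $\vee$ node of weight more than $L$ a piece by itself. Call these pieces *steep*.
2. Process the other nodes from the leaves upwards. Cut above a node as soon as it and the nodes still attached below it have total weight at least $L$.

Every piece that is not steep has weight at most $2L$. Each steep node causes at most two cuts, and each other cut removes weight at least $L$. So the number of pieces is at most $1+2kn/L\le\tau^{-4}$.

The *skeleton* is the ordered tree of pieces, each labelled by its top gate and by whether it is steep. There are at most $(8s)^{\tau^{-4}}$ skeletons.

For each skeleton that occurs, we define a product with one factor for each piece that is not steep. Suppose such a piece has top gate $g$, and its child pieces have top gates $g_1,\dots,g_h$. Its factor equals $1$ on $x$ if some partial parse tree at $g$ has unexpanded nodes exactly $g_1,\dots,g_h$ and all its other leaves true on $x$. Otherwise the factor equals $0$.

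Such a partial tree can be completed by arbitrary parse trees at the $g_i$. Hence its number of leaves on $x_v$ is at most the $v$th coordinate of
$$\mathrm{Var}(g)-\sum_i\mathrm{Var}(g_i).$$
This vector is the total charge of the piece, and we take its support as the set $S_j$. Then $|S_j|\le2L$, and $v$ lies in at most $\mathrm{Var}(\text{output})_v\le k-1$ of these sets. So the product is thin.

An accepting parse tree makes the product of its own skeleton equal to $1$. Conversely, if a product equals $1$, the partial trees witnessing its factors join with the steep nodes to form an accepting parse tree. $\square$

**Lemma 5.2.** *The acceptance probability of a randomized syntactic read-$(k-1)$ Boolean program of size $s$ is a sum of at most $(8s)^{\tau^{-4}}$ thin products over $V$.*

*Proof.* Define $\mathrm{Var}(g)$ using the paths from $g$ to a sink, and keep $L$ as above. Call an edge a *frontier edge* if $\lfloor\|\mathrm{Var}(\cdot)\|/L\rfloor$ decreases along it. A path has at most $kn/L$ frontier edges. Group the accepting paths by their sequence of frontier edges. There are at most $(2s+1)^{kn/L}$ groups.

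The probability of a group is a product of the probabilities of taking its frontier edges and of crossing the gaps before, between and after them. The factor for an edge depends on at most one variable. The factor for a gap from $g$ to $g'$ depends only on the support of $\mathrm{Var}(g)-\mathrm{Var}(g')$, which has fewer than $L$ elements. The differences over all gaps and edges telescope, so each variable is used by at most $k-1$ factors. $\square$

*Proof of Theorem 1.7.* Take $R=3$ and $\beta=1$, so that $1/\tau=2^{O(\sqrt k)}$. By leaving at most three quarters of the variables unused, we may assume that $n=b\ell^2$.

Suppose a syntactically read-$(k-1)$ circuit of size $s$ computes $f$ or $\neg f$. Lemma 5.1 and Corollary 4.4 give
$$1/3-\eta\le(8s)^{\tau^{-4}}\cdot3\eta.$$
Hence $\log s\ge\tau^{86}n-O(1)$. This proves the nondeterministic bound.

Now suppose a randomized program accepts $x$ with probability $a(x)$ and has error at most $\frac12-\sqrt\eta$. Then $\psi\cdot(a-\frac12)\ge\sqrt\eta/3$ everywhere. By Lemma 5.2 and Theorem 4.3,
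$$\sqrt\eta/3\le\big((8s)^{\tau^{-4}}+\tfrac12\big)\eta.$$
Hence $\log s\ge\tau^{86}n/2-O(1)$. $\square$

### 5.1 Larger alphabets, monotone circuits and tropical circuits

Over a large constant alphabet, $\eta$ is small enough to pay for making a semantic restriction syntactic.

**Lemma 5.3.** *Fix $k$ and $\varepsilon$, put $\beta=\varepsilon/k$, and choose $R$ so that $Q^{\tau^{86}}\ge8k^2$. Suppose a circuit of size $s$ computes $f$, and every $x\in f^{-1}(1)$ has an accepting parse tree with at most $(k-\varepsilon)n$ literal leaves. Then $s\ge2^n$ for all large $n$.*

*Proof.* In such a parse tree, at least $\beta n$ variables occur fewer than $k$ times. One set $W$ is this set of variables for at least a $2^{-n}$ fraction of $f^{-1}(1)$.

Build a new circuit with a gate $(g,d)$ for each old gate $g$ and each $d\in\{0,\dots,k-1\}^W$. This gate tests whether $g$ has an accepting parse tree with exactly $d_v$ leaves on $x_v$, for all $v\in W$. At an $\vee$ gate we keep $d$, and at an $\wedge$ gate we take the disjunction over all splittings of $d$. The output is the disjunction over all $d$ at the old output.

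The new circuit has size $s'=O(sk^{2n})$, is syntactically read-$(k-1)$ on $W$, and accepts only inputs in $f^{-1}(1)$. Therefore
$$2^{-n}(1/R-\eta)\le(8s')^{\tau^{-4}}R\,Q^{-\tau^{82}n}.$$
For large $n$, this gives $8s'\ge(4k^2)^n/(2R^2)$. So $s=\Omega(4^n/R^2)$. $\square$

*Proof of Theorem 1.8.* Part 1 follows directly from Lemma 5.3.

For part 2, take the circuit of the oblivious program for $f$. Replace each literal $[x_v=a]$ by a new variable $y_{v,a}$, and eliminate the constants. The result is a monotone circuit $M$ of size $O(n)$. Let $g$ be its function. Every monomial of $M$ has total degree exactly $k$ in $\{y_{v,a}:a\in\Sigma\}$, for each $v$. So $M$ is read-$k$.

Put $E(x)=\{y_{v,x_v}:v\in V\}$. On the indicator vector of $E(x)$, the function $g$ equals $f(x)$. If $f(x)=1$, then $E(x)$ is a prime implicant, since every monomial involves every $v$. Substituting the literals back into a read-$(k-1)$ circuit for $g$ thus gives a circuit to which Lemma 5.3 applies.

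For part 3, take the family of prime implicants of $g$. Every monomial of $M$ contains a prime implicant. Every prime implicant is the support of a monomial with individual degrees at most $k$. So $M$, evaluated over $(\min,+)$, approximates the family within factor $k$.

Suppose another circuit achieves factor $k-\varepsilon$. By scaling the weights to infinity, we may replace any constants in it by $0$. Weights in $\{0,1\}$ then show that its Boolean version computes $g$, because its output is zero exactly when $\mathrm{OPT}=0$.

Given $x\in f^{-1}(1)$, assign weight $1$ to the variables of $E(x)$ and weight $kn$ to all others. The output is at most $(k-\varepsilon)n$. So some parse tree uses only variables of $E(x)$ and has at most $(k-\varepsilon)n$ variable leaves. Lemma 5.3 applies again. $\square$

## 6 General Boolean programs

It remains to prove Theorem 1.5. Let $R=3$. For a large absolute constant $C$, set
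$$K=\lceil Ck^5/\varepsilon\rceil,\qquad\rho=K^{-2k^2},\qquad\tau=\rho^4,\qquad\delta=256k^2/K.$$
We first treat $n=b\ell^2$. Let $f$ come from a $(k,\tau)$-system, and suppose that a program of size $s$ and length at most $(k-\varepsilon)n$ computes $f$.

### 6.1 Runs, cores and stems

Put $h=\lfloor\tau^3n\rfloor$ and $r=\lceil kn/h\rceil\le\tau^{-4}$. The *trace* of an input lists the nodes $g_0,\dots,g_r$ reached after $0,h,\dots,rh$ steps, where a finished computation stays at its sink. Fix a most frequent trace, and let $X_0$ be its set of inputs. Then $|X_0|\ge2^ns^{-r}$, and $f$ is constant on $X_0$.

On an arbitrary input $x$, *run $j$* starts at $g_{j-1}$ and proceeds for $h$ steps. It *succeeds* if it ends at $g_j$. Thus $x\in X_0$ exactly when all runs succeed. Let $S_j(x)$ be the set of variables queried by run $j$.

Fix an integer $0\le t<k$ and a partition of the runs into groups $0$, $1$ and $2$. For a variable $v$, let $d_i$ be the number of runs in group $i$ that query $v$ on $x$. Define two *cores* and a set of *defects*:
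$$C_1(x)=\{v:(d_0,d_1,d_2)=(0,t,0)\},\qquad C_2(x)=\{v:(d_0,d_1,d_2)=(0,0,t)\},$$
$$D(x)=\big\{v:\ d_0=0,\ \ d_1+d_2\ne t,\ \ \{d_1,d_2\}\cap\{0,t\}\ne\emptyset\big\}.$$

For $i\in\{1,2\}$, let $U_i(x)\supseteq C_i(x)$ be the set of variables that no run outside group $i$ queries. The *$i$-stem* of $x$ is the subcube of inputs that agree with $x$ outside $U_i(x)$. The runs outside group $i$ behave identically throughout this subcube. Hence the $i$-stems partition the set of all inputs.

Let $\Omega$ be the set of ordered pairs of variables that lie together in exactly one block. Then $|\Omega|\le kbn$. For $(u,v)\in\Omega$ with common block $B$, define
$$w_x(u,v)=\begin{cases}\dfrac1{\max(|C_1(x)\cap B|,\,|C_2(x)\cap B|)}&\text{if }u\in C_1(x)\text{ and }v\in C_2(x),\\[2mm]0&\text{otherwise.}\end{cases}$$

**Lemma 6.1.** *If $x$ and $x'$ lie in a common stem, then $\|w_x-w_{x'}\|\le4k\,(|D(x)|+|D(x')|)$.*

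*Proof.* By symmetry, assume it is a $1$-stem. Then every variable has the same $d_0$ and $d_2$ on both inputs. A variable of $C_i(x)$ has $d_0=0$ and $d_2\in\{0,t\}$. On $x'$, it lies in $C_i(x')$ if $d_1+d_2=t$, and in $D(x')$ otherwise. So for both $i$,
$$C_i(x)\,\triangle\,C_i(x')\subseteq D(x)\cup D(x').$$

Every variable lies in $k$ blocks. It therefore suffices to show that adding one element to one core changes the weights within a block by at most $2$ in norm.

Suppose this core has $a$ elements in the block, and the other has $a'\ge1$. The new pairs have total weight at most $1$. The old weights change only if $a\ge a'$, and then by at most $aa'\big(\frac1a-\frac1{a+1}\big)\le1$ in total. If $a'=0$, nothing changes. $\square$

### 6.2 Choosing the groups

**Lemma 6.2.** *There are a value of $t$, a grouping of the runs, and a set $X\subseteq X_0$ with $|X|\ge\rho|X_0|/(16k^3)$, such that every $x\in X$ satisfies*
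$$\|w_x\|\ge\frac{\rho n}8+\frac{4k}\delta\,|D(x)|.\tag{6.3}$$

*Proof.* Fix $x\in X_0$, and let $N_d$ be the number of variables queried by exactly $d$ runs. Since $\sum_ddN_d\le(k-\varepsilon)n$, some $d<k$ has $N_d\ge\varepsilon n/k^2>n/K$.

*The scale.* For $i=1,\dots,2k+1$, let $t_i$ be a value of $d$ that maximizes $N_dK^{-id}$. By the preceding bound, $t_i<k$. The sequence $t_i$ is nonincreasing, so $t_{i-1}=t_i=t_{i+1}$ for some $2\le i\le2k$.

Put $t=t_i$, $\gamma=K^{-i}$ and $\mu=N_t\gamma^t$. Maximality at these three scales gives
$$\mu\ge\gamma^kn\ge\rho n\qquad\text{and}\qquad N_d\gamma^d\le K^{-|d-t|}\mu\quad\text{for all }d.$$
Place each run independently in group $1$ with probability $\gamma$, in group $2$ with probability $\gamma$, and in group $0$ otherwise.

*Few defects.* A variable queried by $d\ne t$ runs is a defect with probability at most
$$\Big(2+2\binom dt\Big)\gamma^d\le4k^{|d-t|}\gamma^d.$$
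Here we used $\binom dt\le(t+1)^{d-t}$ for $d>t$. Hence
$$\mathbb E|D(x)|\le4\mu\sum_{d\ne t}(k/K)^{|d-t|}\le16k\mu/K.$$

*Large weight.* For a block $B$, let $L_B$ be the set of variables that are queried by exactly $t$ runs and are loose in $B$ with respect to the sets $S_j(x)$. By Lemma 3.2, $\sum_B|L_B|\ge N_t-k^3\tau n$.

Both $|C_1(x)\cap L_B|$ and $|C_2(x)\cap L_B|$ have mean $\gamma^t|L_B|$. Each is a sum of at most $b$ indicators. By looseness, each indicator is independent of all but at most $k\tau b$ of them. So both variances are at most $k\tau b^2$, and
$$\mathbb E\min\big(|C_1(x)\cap B|,|C_2(x)\cap B|\big)\ge\gamma^t|L_B|-2b\sqrt{k\tau}.$$

This minimum would be the total weight in $B$ if all pairs from $B$ belonged to $\Omega$. Each $u\in B$ forms a pair outside $\Omega$ with at most $k\tau b$ elements of $B$. So omitting those pairs loses weight at most $k\tau b$. Summing over the $kn/b$ blocks gives
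$$\mathbb E\|w_x\|\ge\mu-4k^3\sqrt\tau\,n\ge\mu/2.$$

*Averaging.* The random variable $\|w_x\|-\frac{4k}\delta|D(x)|$ is at most $kn$ and has mean at least $\mu/4\ge\rho n/4$. So (6.3) holds with probability at least $\rho/(8k)$.

There are at most $2k^2$ possible pairs $(t,\gamma)$. Take the most frequent pair over $x\in X_0$, and then the best grouping for that pair. $\square$

### 6.3 Finding a dense rectangle

*Proof of Theorem 1.5.* Fix the objects given by Lemma 6.2, and put
$$\Delta=n-\log|X|\le r\log s+\log(16k^3/\rho).$$
For $x\in X$, let $\nu_x=w_x/\|w_x\|$. This is a distribution on $\Omega$ whose probabilities are at most $8/(\rho n)$. If $x,x'\in X$ lie in a common stem, then Lemma 6.1 and (6.3) give
$$\|\nu_x-\nu_{x'}\|\le\frac{2\|w_x-w_{x'}\|}{\max(\|w_x\|,\|w_{x'}\|)}\le4\delta.\tag{6.4}$$

*Sampling a packing.* Let $m=\lfloor\rho n/(64k^2b^2)\rfloor$. Choose $x$ uniformly from $X$, and let $Z$ be a list of $m$ independent samples from $\nu_x$.

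Say that two pairs *conflict* if some block contains an element of each. A pair conflicts with at most $4k^2b^2$ pairs of $\Omega$. So each sample conflicts with some other sample with probability at most $1/2$.

The samples without conflicts form a $2$-packing, which is determined by $Z$. Let $m'$ be its size and $A_1,A_2$ its sides. Then $\mathbb Em'\ge m/2$ and $A_i\subseteq C_i(x)$.

For $i\in\{1,2\}$, let $\mathcal Y_i$ be the set of all $y\in X$ that agree with $x$ outside $A_i$ and satisfy $A_1\subseteq C_1(y)$ and $A_2\subseteq C_2(y)$. We bound the sizes of these two sets from above and from below.

*The upper bound.* Take $y_1\in\mathcal Y_1$ and $y_2\in\mathcal Y_2$. Let $z$ agree with $y_1$ on $A_1$, with $y_2$ on $A_2$, and with $x$ elsewhere.

The input $z$ differs from $y_1$ only on $A_2\subseteq C_2(y_1)$, so the runs of groups $0$ and $1$ succeed on $z$. It differs from $y_2$ only on $A_1\subseteq C_1(y_2)$, so the runs of group $2$ succeed too. Hence $z\in X_0$.

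Thus $f$ is constant on this rectangle. Lemma 3.4 with $p=Q=2$ shows that its density is at most $3\cdot2^{-m'/64}$. Therefore
$$\log|\mathcal Y_1|+\log|\mathcal Y_2|\le2m'-m'/64+2.\tag{6.5}$$

*The lower bound.* Fix $i$. Let $\sigma$ be the $i$-stem of $x$, and let $U$ be its set of free variables. The numbers $2^{|U|-n}$ sum to $1$ over all $i$-stems. So $H(\sigma)\le n-\mathbb E|U|$, and
$$H(x\mid\sigma)\ge\mathbb E|U|-\Delta.$$

We next show that $Z$ reveals little about $x$ beyond $\sigma$. In each $i$-stem that meets $X$, choose some $x^*\in X$ and put
$$\bar\nu_\sigma=(1-\delta)\nu_{x^*}+\delta\cdot\mathrm{Unif}(\Omega).$$
By (6.4), the total variation distance between $\nu_x$ and $\bar\nu_\sigma$ is at most $3\delta$. Their ratio is everywhere at most $\Lambda=8kb/(\rho\delta)$. For $0\le a\le\Lambda$, we have $a\ln a\le\max(a-1,0)\,(1+\ln\Lambda)$. It follows that
$$\mathrm{KL}(\nu_x\,\|\,\bar\nu_\sigma)\le3\delta\log(e\Lambda)=O\Big(\frac{k^4\log K}{K}\Big)\le\frac1{500},$$
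provided $C$ is large enough. Consequently,
$$I(x;Z\mid\sigma)\le\mathbb E\,\mathrm{KL}\big(\nu_x^{\otimes m}\,\|\,\bar\nu_\sigma^{\otimes m}\big)\le m/500.$$

Given $\sigma$ and $Z$, the input $x$ is specified by its $|U|-m'$ bits on $U\setminus A_i$, followed by an element of $\mathcal Y_i$. So
$$\mathbb E|U|-\Delta-m/500\le H(x\mid\sigma,Z)\le\mathbb E\big[|U|-m'\big]+\mathbb E\log|\mathcal Y_i|.$$
This gives
$$\mathbb E\log|\mathcal Y_i|\ge\mathbb Em'-\Delta-m/500.\tag{6.6}$$

*Conclusion.* Take expectations in (6.5), and apply (6.6) for both values of $i$. We get
$$m/128\le\mathbb Em'/64\le2\Delta+m/250+2,$$
so $\Delta\ge m/600-1$. The quantities $1/\rho$, $b$ and $r$ are all at most $(k/\varepsilon)^{O(k^2)}$. Hence $\log s\ge n/(k/\varepsilon)^{O(k^2)}$ once $n\ge(k/\varepsilon)^{ck^2}$.

For general $n$, use the construction with $\varepsilon/2$ on the largest $n'=b\ell^2\le n$, and leave the other variables unused. After increasing $c$, we have $n'\ge(1-\frac\varepsilon{2k})n$. So $(k-\varepsilon)n\le(k-\varepsilon/2)n'$, and the bound just proved applies. $\square$

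## 7 Open problems

Theorem 1.5 covers only deterministic programs, because its entropy calculation needs the stems to partition the cube. Theorem 1.8 allows nondeterminism, but its alphabet depends on $k$ and $\varepsilon$. Is there an equally sharp length hierarchy for nondeterministic or bounded-error programs over two letters?

Our hierarchies also stop at different places: at $k$ of order $\sqrt{\log n/\log\log n}$ for semantic programs, and of order $\log^2n$ for syntactic ones. We do not know whether functions of the kind in Definition 2.3 still need all $k$ reads when $k$ is larger, for instance when $k=n^{0.01}$.
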